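# Classification of non-orientable 3-manifolds and of finite group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm which decides whether two compact 3-manifolds are homeomorphic, with no assumption of orientability. The same method decides whether two actions of a finite group on compact 3-manifolds are conjugate, and whether two compact 3-orbifolds are isomorphic.

## 1. Introduction

### 1.1. The classification problem

Triangulated 3-manifolds are easy to enumerate, so classifying them amounts to deciding when two of them are homeomorphic. For orientable manifolds this can be done. Matveev [Mat] completed the programme of Haken, Waldhausen and Hemion for orientable Haken manifolds with boundary pattern. After geometrisation, the closed case was treated by Scott and Short [SS] and by Kuperberg [Kup]; see also the surveys [AFW] and [Lac, Theorem 3.1]. Spatial graphs in $S^3$ were classified in [FMQS].

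All these results assume orientability, and we know of no earlier solution without this assumption. Passing to the orientation double cover does not remove it, since one must then decide whether two involutions are conjugate. We solve the latter problem for all finite groups.

**Theorem.** *There are algorithms to decide:*

1. *whether two compact 3-manifolds are homeomorphic;*
2. *whether two effective simplicial actions of a finite group on compact connected 3-manifolds are conjugate;*
3. *whether two compact 3-orbifolds are isomorphic.*

*The manifolds and orbifolds may be non-orientable or reducible, and may have arbitrary boundary.*

Our starting point is Baroni's classification of genus-two surfaces in $S^3$ [Bar]. To decide whether pieces can be matched along their boundaries, he first describes *all* homeomorphisms between the pieces, by a finite list together with explicit twists. The matching problem then becomes a finite search combined with integer linear systems. We carry out this plan for pieces which may be non-orientable and may have cone points. Baroni cuts along canonical discs. Our cutting surfaces are not canonical, so we connect all possible choices by moves of bounded size. We make no claim about running time.

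In Section 2 we define the pieces, called atoms, and turn them into closed orbifolds. In Section 3 we compute the homeomorphisms between atoms; only Theorem 3.1 is needed afterwards. Section 4 contains the classification algorithm.

### 1.2. Notation

**Categories.** Spaces are given by triangulations and homeomorphisms are PL. We pass to the smooth category when quoting geometric results. An orbifold is given by its triangulated underlying space, with the strata labelled by their local groups. We write $P^2$ for the projective plane.

**Searches.** Simplicial subspaces and maps can be enumerated, as can homomorphisms of finitely presented groups. An object which is known to exist, and whose defining property admits a finite verification, can therefore be found *by search*.

**Finite index.** Suppose that a subgroup of a finitely generated group has finite index and decidable membership. We can then enumerate its cosets and compute generators for it. We call this *Schreier's method*.

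### 1.3. Classical results

**Theorem 1.1** ([JT], [Kup]). *One can decide whether a closed orientable 3-manifold is irreducible, and whether it is $S^3$. If it is irreducible, one can compute its geometric decomposition and the geometry of each part. Given two compact orientable 3-manifolds with finite-volume hyperbolic interiors, one can list the finitely many isotopy classes of homeomorphisms between them.*

**Theorem 1.2.**

1. (Segal [Seg].) *One can decide whether two virtually polycyclic groups are isomorphic, and compute generators for the automorphism group of such a group.*
2. (Dahmani–Guirardel [DG].) *The same holds for word-hyperbolic groups, possibly with torsion, which are equipped with finitely many tuples of elements. Here isomorphisms must send each tuple to a conjugate of the corresponding tuple.*

**Theorem 1.3.** *Let a finite group act smoothly on a closed orientable 3-manifold $N$.*

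1. ([Dun].) *If $N$ is reducible, some sphere which bounds no ball is equal to or disjoint from each of its translates.*
2. ([MS], [DL].) *If $N$ is geometric, it has an invariant geometric structure.*
3. ([MS].) *If $N$ is irreducible and not geometric, its JSJ tori can be chosen invariant.*

*Moreover, a finite group acting on a compact Seifert manifold with hyperbolic base preserves a Seifert fibration, and one acting on $T^2\times I$ preserves a product structure* [MS].

**Theorem 1.4** (Mostow–Prasad, Bieberbach, [Mac], [LR], [ZVC]). *Every isomorphism between lattices in $\mathrm{Isom}(\mathbb H^3)$ is induced by an isometry. If $X$ is one of $\mathbb E^2$, $\mathbb H^2$, $\mathbb E^3$, Nil or Sol, every isomorphism between cocompact discrete subgroups of $\mathrm{Isom}(X)$ is induced by an equivariant homeomorphism of $X$. For $X=\mathbb E^2$, this homeomorphism is unique up to equivariant isotopy.*

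We also use three facts about small manifolds.

- An involution of $B^3$ which is free on the boundary is conjugate to the antipodal map [Liv].
- Every homeomorphism of $P^2$ is isotopic to the identity.
- Every homeomorphism between spherical 3-manifolds is isotopic to an isometry; see [McC].

### 1.4. Examples

- The orientation cover does not determine the manifold. For example, $S^2\times S^1$ covers both $P^2\times S^1$ and the twisted sphere bundle.
- Irreducibility does not pass to the orientation cover. Remove neighbourhoods of the eight singular points of $T^3/\pm1$, and double the result. This gives an irreducible manifold whose orientation cover is $T^3\#T^3\#7(S^2\times S^1)$.
- For group actions, the way in which the pieces are joined carries real information. Free actions on handlebodies are classified by Nielsen classes of generating tuples [MW], even though all the pieces are balls.

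## 2. Atoms

### 2.1. Definitions

A *piece* is a compact connected polyhedron $P$ which is a 3-manifold except at finitely many interior *cone points*, whose links are projective planes. It comes with a compact, possibly empty, *marked* subsurface $A\subset\partial P$. We write $R$ for the closure of $\partial P\setminus A$, and $P^\circ$ for the complement of the cone points.

A *cutting surface* is a sphere, a two-sided projective plane, or a properly embedded disc with boundary in the interior of $R$, lying in $P^\circ$. It is *inessential* if, respectively, it bounds a ball, it bounds a cone on $P^2$, or it cobounds a ball with a disc in $R$.

**Definition.** An *atom* is a piece in which every cutting surface is inessential. The *trivial* atoms are $S^3$, the ball $B^3$ with $A=\emptyset$, and the suspension $\Sigma P^2$.

The suspension and the unmarked cone on $P^2$ are atoms by Livesay's theorem.

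### 2.2. The mirror orbifold

We use the reflection construction, for which see [Dav]. Triangulate $A$ and subdivide barycentrically. The resulting complex is flag, and $\partial A$ is a full subcomplex. The *faces* of $P$ are the dual cells of its vertices, together with the components of $R$.

Make $P$ into a closed orbifold $O$ as follows. Faces are mirrors, adjacent faces meet at right angles, and cone points are modelled on $\mathbb R^3/\pm1$. Put $G=\pi_1(O)$.

Define a homomorphism
$$G\longrightarrow(\mathbb Z/2)^{\{\text{faces}\}}\times\mathbb Z/2$$
by sending the reflection in a face to the corresponding basis vector, and a loop in $P^\circ$ to its orientation character in the last factor. Let $\Gamma$ be the image. The homomorphism is injective on all local groups, and its kernel preserves orientation. Hence
$$O=N/\Gamma$$
for a closed orientable manifold $N$, which we can construct.

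**Lemma 2.1.** *If $G$ is finite, then $P$ is a closed orientable manifold, or $A=\emptyset$ and $P$ is the ball, the suspension of $P^2$, or the cone on $P^2$. In these three cases $N=S^3$.*

*Proof.* The group $G$ maps onto the right-angled Coxeter group on the faces. If $A\neq\emptyset$, there are two disjoint faces and this group is infinite. So $A=\emptyset$.

By geometrisation and Theorem 1.3, we may assume that $G\subset \mathrm O(4)$. As $O$ has no corners, the orientation-preserving subgroup $G^+$ acts freely on $S^3$. If $G=G^+$, we are done.

An element of $G\setminus G^+$ has both $1$ and $-1$ as eigenvalues. Its square fixes a circle, and is therefore trivial. The element is thus $\rho$ or $-\rho$ for a reflection $\rho$. Two distinct such elements with the same sign have a non-trivial product which fixes a circle. Hence there is at most one of each sign, and $G$ is $\langle\rho\rangle$, $\langle-\rho\rangle$ or $\langle\rho,-\rho\rangle$. These give the three listed pieces, and in each case $G=\Gamma$. ∎

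**Proposition 2.2.** *A piece $P$ is an atom if and only if $N$ is irreducible. In particular, atoms and trivial atoms can be recognised.*

*Proof.* Suppose that $P$ is an atom and $N$ is reducible. Take a sphere as in Theorem 1.3(1). After replacing it with a boundary component of an invariant regular neighbourhood, we may assume that its stabiliser preserves its sides. Its image in $O$ then misses the cone points. This image is a sphere, a two-sided projective plane, or a disc $D$ with $0$, $2$ or $3$ corners. In the first two cases it bounds a ball or a cone, so the original sphere bounds a ball.

In the third case, $\partial D$ meets at most three faces, and they are pairwise adjacent. At most one is a component of $R$.

- If none is, their union is a disc, by flagness.
- If one is, then by fullness the others, if any, form a disc which meets it in a single arc. So $\partial D$ can be isotoped into $R$. Since $P$ is an atom, $\partial D$ bounds a disc in the union of these faces.

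Either way, $\partial D$ bounds a disc in $\partial P$ which meets the corner locus in the empty set, an arc or a tripod. This disc and $D$ cobound a ball, whose preimage in $N$ is a union of balls. This is again a contradiction.

Conversely, let $N$ be irreducible. By Lemma 2.1 we may assume that $N\ne S^3$. A cutting surface lifts to disjoint spheres, each bounding a unique ball. Two of these balls cannot cover $N$, and they cannot be nested because $\Gamma$ is finite. Hence they are disjoint.

The stabiliser of one ball is trivial, or is generated by an involution which acts on the boundary freely or as a reflection. The quotient is accordingly a ball, a cone (by Livesay's theorem), or a half-ball (by Smith theory). So the cutting surface is inessential.

The last assertion follows from Theorem 1.1 and Lemma 2.1. ∎

## 3. Homeomorphisms of atoms

### 3.1. Rationale

Fix a finite group $H$. A *decorated* piece is a piece with a principal $H$-bundle $E\to P^\circ$. When comparing two decorated pieces, or disjoint unions of them, we are given a bundle isomorphism
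$$\varphi\colon E|_A\to E'|_{A'}$$
covering a homeomorphism $A\to A'$. We choose the cells of $A'$ to be the images of those of $A$. An *isomorphism* is a bundle isomorphism which covers a homeomorphism $P\to P'$ and extends $\varphi$.

Let $\widehat E$ be the fibre product of $E$ with the orientation cover of $P^\circ$. It is a principal bundle for $\widehat H=H\times\mathbb Z/2$. Let $\Omega(P)$ be the finite $\widehat H$-set consisting of the components of $\widehat E$, of $\widehat E|_R$, and of the restrictions of $\widehat E$ to the links of the cone points. The *type* of an isomorphism is the induced bijection $\Omega(P)\to\Omega(P')$. We shall see in Section 4 that gluing depends only on types.

**Theorem 3.1.** *Given two decorated atoms, one can compute the set of types of isomorphisms between them.*

The main case is that in which $G$ is infinite, so that $N$ is aspherical. We assume this for both atoms until Section 3.7.

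### 3.2. The geometric decomposition

If $N$ has geometry $\mathbb E^3$, Nil or Sol, we call $O$ *solvable*. It is then geometric by Theorem 1.3, and $G$ is virtually polycyclic.

Otherwise, take the invariant geometric decomposition of $N$ and thicken its tori and Klein bottles to $I$-bundles. This divides $N$, and hence $O$, into *blocks*. A block is *hyperbolic*, *Seifert* (with hyperbolic base), or *flat* (one of the $I$-bundles). There may be just one, closed, block. By Theorem 1.1 we can find this decomposition by search.

Theorem 1.3 does not cover hyperbolic blocks with boundary, so we deduce that case.

**Lemma 3.2.** *The interior of a hyperbolic block of $O$ is a finite-volume hyperbolic orbifold.*

*Proof.* Write the block as $Q/\Gamma_Q$, where $Q$ is a block of $N$ with non-empty boundary. By Mostow–Prasad rigidity, there is an isometric action of $\Gamma_Q$ on $Q$ inducing the same homomorphism to $\mathrm{Out}(\pi_1Q)$. This homomorphism is injective by Borel's theorem on aspherical manifolds with centreless fundamental group [LR]. The two quotient orbifolds thus have the same fundamental group.

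The stabiliser of a boundary torus acts on its homology by commuting involutions, and so preserves a slope. Choose such slopes equivariantly, and perform orbifold Dehn filling along them with cone angle $2\pi/n$. Finite actions on a torus are conjugate to affine ones, so both actions extend over the filling.

For large $n$ the filled orbifold is hyperbolic, by Thurston's Dehn filling theorem. Apply Theorem 1.3(2) to a finite characteristic manifold cover. It shows that the quotients by both actions are closed hyperbolic orbifolds. They have the same fundamental group, so they are isometric.

If $n>8$, the cores of the fillings are distinguished by the orders of their local groups, and the isometry matches them. Removing their neighbourhoods proves the lemma. ∎

### 3.3. Rigidity

**Proposition 3.3.** *Every isomorphism $\alpha\colon G\to G'$ is induced by a homeomorphism of orbifolds $O\to O'$. If $O$ is not solvable, the homeomorphism can be chosen to preserve blocks.*

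*Proof.* The solvable case is Theorem 1.4. Assume that $O$, and hence $O'$, is not solvable.

**The tree.** Let $\mathcal T$ and $\mathcal T'$ be the trees dual to the decompositions of the universal covers. The isomorphism $\alpha$ restricts to an isomorphism between finite-index subgroups of $\pi_1N$ and $\pi_1N'$. Geometric decompositions lift to finite covers and, by Waldhausen's theorem, are determined by the fundamental group. We obtain an isomorphism $\mathcal T\to\mathcal T'$ which preserves the kinds of blocks and is equivariant for these subgroups. Distinct vertices have non-commensurable stabilisers, so it is $\alpha$-equivariant.

We now construct an equivariant homeomorphism on one lift of each block, matching boundary planes as the trees prescribe. Let $G_v$ be the stabiliser of the lift.

**Hyperbolic blocks.** Use Lemma 3.2 and Theorem 1.4.

**Flat blocks.** The lift is $\mathbb E^2\times I$ with a product action. The kernel of the action on $\mathbb E^2$ is the largest finite normal subgroup of $G_v$. So Theorem 1.4 gives an equivariant map on the first factor. On the second, use the identity or the reflection.

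**Seifert blocks.** The lift is a bundle of lines over a simply connected surface $D$. The kernel $K$ of the action on $D$ is infinite cyclic or infinite dihedral, and is the largest virtually cyclic normal subgroup of $G_v$. Thus $\alpha(K)=K'$. Give the fibres invariant metrics in which a generator of the translation subgroup of $K$ has translation length $1$.

The induced isomorphism $G_v/K\to G'_v/K'$ preserves peripheral subgroups. It is realised by an equivariant homeomorphism $h\colon D\to D'$: make the boundaries of the base orbifolds into mirrors, and apply Theorem 1.4.

For $x\in D$, consider the $K$-equivariant isometries from the fibre over $x$ to the fibre over $h(x)$. They form an affine line if $K$ is cyclic, and a point if $K$ is dihedral. The group $G_v/K$ acts on this bundle of affine spaces, and acts properly on $D$. Averaging with a partition of unity, as in the Seifert construction of Conner and Raymond [LR], gives an invariant section. This section is the required homeomorphism.

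**Gluing.** Extend these maps equivariantly to all lifts of blocks. On each boundary plane we have two $\alpha$-equivariant homeomorphisms. By Theorem 1.4 they are equivariantly isotopic, so we can make them agree by a change in a collar. ∎

### 3.4. The extension problem for a block

Suppose that $O$ and $O'$ are not solvable. Their decompositions give graphs of groups, with vertex groups $G_v$ and plane crystallographic edge groups $G_e$. Every edge joins a flat block to a non-flat one.

By Proposition 3.3 and [Bas], an isomorphism $G\to G'$ is described, up to an inner automorphism, by the following data:

- an isomorphism of the underlying graphs, which we suppress from the notation;
- isomorphisms $\alpha_e\colon G_e\to G_e'$;
- for each vertex $v$, an isomorphism $\alpha_v\colon G_v\to G'_v$ and elements $c_{v,e}\in G_v'$, one for each incident edge, such that
$$\alpha_v(x)=c_{v,e}\,\alpha_e(x)\,c_{v,e}^{-1}\qquad\text{for }x\in G_e. \tag{1}$$

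Conversely, any such data define an isomorphism. A change of $\alpha_e$ by an inner automorphism can be absorbed into the elements $c_{v,e}$.

Once the $\alpha_e$ are fixed, we call a tuple $(\alpha_v,(c_{v,e})_e)$ satisfying (1) a *solution at $v$*. When $G'=G$ and all the $\alpha_e$ are identities, the solutions at $v$ form a group $\mathcal S_v$ under composition. In general, $\mathcal S_v$ acts transitively on the set of solutions.

**Proposition 3.4.** *Given the $\alpha_e$, one can decide whether there is a solution at $v$, find one if so, and compute generators of $\mathcal S_v$.*

We will meet finite systems of equations whose unknowns lie in virtually abelian groups. Once each unknown is assigned a class modulo a finite-index normal lattice, such a system is linear over $\mathbb Z$. We can therefore solve it completely.

*Proof for flat blocks.* After an inner automorphism of $G'_v$, we may assume that $c_{v,e}=1$ for one incident edge $e$.

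If there is a second incident edge, then $G_v=G_e$. The only unknown is the second conjugator, and the normalised elements of $\mathcal S_v$ form the centre $Z(G_e)$.

Otherwise, $G_e$ has index two in $G_v$. Choose $s\in G_v\setminus G_e$. The only unknown is $\alpha_v(s)\in G'_v\setminus G'_e$, and the normalised elements of $\mathcal S_v$ form the lattice
$$\{z\in Z(G_e):(zs)^2=s^2\}.$$
In both cases we have a system of the kind just described. ∎

*Proof for hyperbolic blocks.* Let $m=\max(|\Gamma|,|\Gamma'|)$. Let $\pi\subset G_v$ and $\pi'\subset G'_v$ be the intersections of all subgroups of index at most $m$. These are fundamental groups of orientable hyperbolic manifolds, and they have trivial centralisers.

Hence isomorphisms $G_v\to G'_v$ correspond to those isomorphisms $\pi\to\pi'$ which carry $G_v/\pi\subset\mathrm{Out}(\pi)$ to $G'_v/\pi'$. By Theorem 1.1, we can list them up to inner automorphisms.

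For each one, find by search elements conjugating the images of the edge groups to edge groups. Edge groups are self-normalising, so (1) can now be tested inside $G_e'$. It determines $c_{v,e}$ up to $Z(G_e')$. Thus $\mathcal S_v$ is generated by inner automorphisms, these centres, and finitely many known solutions. ∎

### 3.5. Seifert blocks

*Proof of Proposition 3.4 for Seifert blocks.* Let $K$ be as in Proposition 3.3, and let $B=G_v/K$. To compute $K$, find by search an infinite cyclic normal subgroup $Z$ of $G_v$. The quotient $G_v/Z$ is word-hyperbolic, so its finite subgroups can be listed up to conjugacy. The largest normal one is $K/Z$.

If some $\alpha_e$ fails to send $K$ onto $K'$, there is no solution. Otherwise, mark $B$ with generating tuples of the groups $G_e/K$, and mark $B'$ with their images under the $\alpha_e$. Apply Theorem 1.2(2). Either there is no marked isomorphism, and hence no solution, or we obtain a marked isomorphism $\beta_0\colon B\to B'$. We also obtain generators of the group $\mathcal A$ of marked outer automorphisms of $B$.

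**Lifting one isomorphism.** Let $\beta\colon B\to B'$ be a marked isomorphism. Take generators $x_i$ of $G_v$, and lifts $y_i\in G'_v$ of the elements $\beta(x_iK)$. For each edge, fix a lift $c_e$ of an element which conjugates the marked tuple as required. Peripheral subgroups of $B'$ are self-normalising, so every solution inducing $\beta$ has the form
$$\alpha_v(x_i)=k_iy_i,\qquad c_{v,e}=c_ez_e,\qquad k_i\in K',\quad z_e\in G_e'.$$

The relations of $G_v$ give equations in $K'$, and (1) gives equations in the groups $G_e'$. The map $\alpha_v$ is bijective exactly when it restricts to an isomorphism $K\to K'$. This means that it sends a generating translation $t$ to a generating translation, and that $K\cong K'$. Fix the sign of $\alpha_v(t)$ and the classes of the unknowns modulo translations. All the conditions then become integer linear equations, so we can decide whether $\beta$ lifts.

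Now let $\beta$ be the identity. Consider the solutions which fix $t$ and in which all unknowns are translations. They compose by addition, and they have finite index among the solutions inducing $\beta$. The same computation therefore gives generators for the kernel of $\mathcal S_v\to\mathcal A$.

**The image has finite index.** Let $\mathcal A_0$ be the image of $\mathcal S_v$ in $\mathcal A$. As in Proposition 3.3, elements of $\mathcal A$ are induced by homeomorphisms of the base orbifold.

Remove from the base an open regular neighbourhood of its boundary and singular set, and one further disc. Call the remaining surface $F$. Homeomorphisms supported in $F$ represent a finite-index subgroup of $\mathcal A$. Indeed, up to isotopy, there are only finitely many ways to permute and reflect the parts that were removed.

Over $F$, the block is a bundle whose fibre is a circle or a mirrored interval. Since $F$ retracts to a graph, the structure group reduces to $\mathbb Z/2$. The bundle is thus associated with a double cover of $F$. Among homeomorphisms of $F$ fixing $\partial F$, those having a lift which fixes the boundary of the double cover form a finite-index subgroup. Each of these lifts to a homeomorphism of the block which is the identity on its boundary. Hence $\mathcal A_0$ has finite index.

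**Conclusion.** Membership in $\mathcal A_0$ is decidable by the first step. Schreier's method gives generators of $\mathcal A_0$, and hence of $\mathcal S_v$. It also gives representatives $a_1,\dots,a_r$ of $\mathcal A/\mathcal A_0$. A solution exists if and only if some $\beta_0a_j$ lifts. ∎

### 3.6. Assembling the blocks

**Proposition 3.5.** *One can decide whether $G\cong G'$, and compute generators of $\mathrm{Aut}(G)$.*

*Proof.* A solvable and a non-solvable orbifold have non-isomorphic groups. If both are solvable, use Theorem 1.2(1). Otherwise, fix one of the finitely many graph isomorphisms which preserve the kinds of blocks. Following the argument of [Kup] and [Bar] for JSJ tori, we bound the possibilities for the linear part of $\alpha_e$.

Consider the flat block incident to $e$. If it is adjacent to a hyperbolic block, the finite list computed in Section 3.4 leaves finitely many linear parts.

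If not, a lift of the flat block lies between two lifts of Seifert blocks. Their fibres determine two lines in the translation lattice of $G_e$, and these are distinct by minimality of the geometric decomposition. The linear part must send primitive vectors on these lines to primitive vectors on the corresponding lines. Again there are finitely many possibilities.

Isomorphisms of plane crystallographic groups with a given linear part fall into finitely many classes modulo inner automorphisms, because the first cohomology of the point group with coefficients in the lattice is finite. We can list these classes by linear algebra.

We therefore have finitely many families $(\alpha_e)$ to try, and Proposition 3.4 decides each of them. If $G'=G$, choose one automorphism for each successful choice of graph isomorphism and family. Together with the inner automorphisms and the generators of the groups $\mathcal S_v$, these generate $\mathrm{Aut}(G)$. ∎

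### 3.7. Computing types

We return to arbitrary atoms. Let $C$ be the universal cover of $P^\circ$, with its cone points filled in. Call a self-homeomorphism of $O$ *negligible* if it has a lift to $C$ which:

- commutes with the deck group and preserves orientation;
- preserves every lifted face and every lifted cone point.

Negligible homeomorphisms form a normal subgroup.

**Lemma 3.6.** *If $G$ is infinite, a self-homeomorphism of $O$ which induces an inner automorphism is negligible.*

*Proof.* Choose a lift $\tilde h$ to the universal cover $\widetilde N$ which commutes with $G$. By Smith theory, the involution at a lifted cone point has only one fixed point, and the fixed set of a reflection is a plane, called a wall. So $\tilde h$ fixes each lifted cone point and preserves each wall.

On $\widetilde N$, and on each wall, $\tilde h$ commutes with a free cocompact action on a contractible manifold. It is therefore properly homotopic to the identity there, and preserves orientation. It follows that $\tilde h$ preserves both sides of each wall.

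The walls divide $\widetilde N$ into copies of $C$. Distinct copies are separated by a wall, and distinct faces of one copy lie in distinct walls [Dav]. Hence $\tilde h$ preserves $C$ and each of its faces. ∎

**Lemma 3.7.** *For any two atoms, one can decide whether $O\cong O'$ and find a homeomorphism if so. One can also find finitely many self-homeomorphisms of $O$ which generate all of them modulo negligible ones.*

*Proof.* If $G$ is infinite, use Proposition 3.5. By Proposition 3.3, the resulting isomorphisms are induced by homeomorphisms, which we find by search. Lemma 3.6 finishes this case.

If $G$ is finite, use Lemma 2.1. For the ball take a reflection, and for the suspension take the exchange of the two cone points. For the cone, every homeomorphism is negligible.

The remaining atoms are spherical manifolds. Find models $S^3/G$ and $S^3/G'$ by search. Modulo negligible maps, a homeomorphism is determined by its degree and the outer isomorphism it induces. Such a pair is realised if and only if it is realised by an orthogonal matrix. This is a decidable question about real polynomial equations, and there are finitely many pairs. ∎

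*Proof of Theorem 3.1.* Enlarge $\Omega(P)$ by adding the components of $\widehat E$ over each cell of $A$. For the moment, consider all bundle isomorphisms covering orbifold homeomorphisms $O\to O'$.

The bundle $E$ is the quotient of a trivial bundle by the deck group of $C$. Hence a negligible homeomorphism lifts to an automorphism of $E$ which acts trivially on the enlarged set.

The generators from Lemma 3.7 act computably on the finite set of isomorphism classes of $H$-bundles over $P^\circ$. We can thus decide whether some homeomorphism carries $E$ to $E'$, and find one if so. Schreier's method gives generators for the stabiliser of the class of $E$. Each of these, and the identity, has finitely many lifts to $E$. The permutations induced by these lifts generate all those induced by automorphisms of $E$. We can therefore list all the induced bijections between the enlarged sets.

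Keep the bijections which agree with $\varphi$ over every cell of $A$. A homeomorphism inducing one of them agrees with $\varphi$ on the set of cells, and hence on the sets of their edges and vertices. By the Alexander trick it can be isotoped, preserving faces, to agree with $\varphi$ on $A$. Its lift then agrees with $\varphi$ on $E|_A$. The bijections we have kept thus restrict to exactly the required types. ∎

## 4. The classification algorithm

### 4.1. Outline

We will deduce the main theorem from the following.

**Theorem 4.1.** *Let a finite group $H$ act freely on compact 3-manifolds $E$ and $E'$. Let $\varphi$ be an equivariant homeomorphism between compact invariant subsurfaces of their boundaries. One can decide whether $\varphi$ extends to an equivariant homeomorphism $E\to E'$.*

We may assume that $M=E/H$ and $M'=E'/H$ are connected. They are decorated pieces without cone points, and we must decide whether they are isomorphic.

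We cut both into atoms. In Section 4.2 we show that any two minimal ways of doing so are connected by moves which use only one extra surface. In Section 4.3 we show that these moves form a finite computable graph.

### 4.2. Reducing systems

Let $\mathcal F$ be a finite family of disjoint cutting surfaces in $M$. To perform *surgery* on $\mathcal F$, cut along it, cone off the resulting spheres and projective planes, and add the resulting discs to $R$. The bundle extends over the balls we add. We call $\mathcal F$ a *reducing system* if surgery produces only atoms. It is *minimal* if no proper subfamily is reducing.

Reducing systems exist. First cut along spheres until the pieces are irreducible. Then compress $R$ as far as possible. Finally, take a maximal family of disjoint, pairwise non-parallel, two-sided projective planes. The first and last steps are finite by the theorems of Kneser and Haken [Hem]. By Proposition 2.2, we can find a minimal reducing system by search.

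We say that a sphere *matches* $S^3$, a disc matches the trivial atom $B^3$, and a projective plane matches $\Sigma P^2$. Two facts follow directly from the definitions.

- **Addition.** A reducing system remains reducing if we add a disjoint cutting surface $\sigma$. One atom is replaced with an isomorphic atom and a trivial atom matching $\sigma$.
- **Deletion.** Suppose that $\sigma\in\mathcal F$ has a matching trivial atom on one side and a different atom on the other. If $\mathcal F$ is reducing, then so is $\mathcal F\setminus\{\sigma\}$.

The next lemma adapts the usual proof of uniqueness of prime decompositions [Hat]; compare also [HM].

**Lemma 4.2.** *Up to isotopy, any two reducing systems are connected by a sequence of reducing systems in which consecutive terms differ by one surface. In particular, they have isomorphic non-trivial atoms.*

*Proof.* Make the systems $\mathcal F$ and $\mathcal F^*$ transverse. If they are disjoint, pass through their union. Otherwise, we reduce their intersection.

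All the surfaces are two-sided. So every circle of intersection is two-sided in both surfaces containing it, and bounds a disc in each. Take an innermost such disc in $\mathcal F^*$. If there are no circles, take a disc cut off by an outermost arc.

Compress the surface $\sigma\in\mathcal F$ which it meets, and push the result slightly off $\sigma$. This gives two cutting surfaces $\sigma_1$ and $\sigma_2$. Add them to $\mathcal F$, one at a time. After surgery, the region between $\sigma$ and $\sigma_1\cup\sigma_2$ becomes a trivial atom matching $\sigma$, and it lies on only one side of $\sigma$. We may therefore delete $\sigma$. The new reducing system meets $\mathcal F^*$ in fewer components. ∎

**Proposition 4.3.** *All minimal reducing systems of $M$ have the same cardinality $s$. Up to isotopy, any two are connected by a sequence as in Lemma 4.2 whose terms have cardinality $s$ or $s+1$.*

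*Proof.* For a reducing system $\mathcal F$, define a graph $\Lambda(\mathcal F)$. It has one vertex for each trivial atom, and one further vertex, the root. It has one edge for each $\sigma\in\mathcal F$, whose ends correspond to the sides of $\sigma$. An end is attached to the atom on that side if this atom is trivial and matches $\sigma$. Otherwise it is attached to the root.

If $\sigma$ is not a loop, it can be deleted. Conversely, suppose that $\mathcal F\setminus\{\sigma\}$ is reducing. By the description of addition, $\sigma$ is not a loop, and $\Lambda(\mathcal F\setminus\{\sigma\})$ is obtained by contracting it. Indeed, the new trivial atom matches only surfaces of the same kind as $\sigma$, so ends of other edges are unaffected.

By induction, a subfamily of $\mathcal F$ is reducing exactly when its complement is a forest in $\Lambda(\mathcal F)$. The minimal reducing subfamilies are therefore the complements of the maximal forests.

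All maximal forests have the same size, and any two are connected by exchanging one edge at a time. The complements of two forests related by one exchange lie in a reducing system with one more surface. This proves the proposition for minimal subfamilies of a single reducing system.

In general, take a sequence as in Lemma 4.2. Consecutive terms have a common minimal reducing subfamily, so we can concatenate the sequences just constructed. ∎

### 4.3. Assemblies

An *assembly* is a connected decorated manifold together with a reducing system. An isomorphism of assemblies must carry one system to the other.

Let $P$ be the disjoint union of the atoms of an assembly, and let $\sigma$ belong to its system. A component of $\widehat E|_\sigma$ determines two elements of $\Omega(P)$, one on each side. These are components over the adjacent atoms if $\sigma$ is a sphere, over $R$ if it is a disc, and over the links of cone points if it is a projective plane. The *record* of $\sigma$ is the $\widehat H$-orbit of this unordered pair.

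**Lemma 4.4.** *Two assemblies are isomorphic if and only if some isomorphism between the unions of their atoms carries one multiset of records to the other. In particular, isomorphism of assemblies is decidable.*

*Proof.* The condition is clearly necessary. For the converse, we isotope the given isomorphism until it respects all the gluings.

A gluing along a sphere is specified by two parametrised balls in $P^\circ$, each with a section of $E$. Such a ball also carries an orientation, so it determines a component of $\widehat E$. Two such balls which determine the same component are ambiently isotopic, together with their sections. To see this, move the centre along a path which lifts to that component, and apply the disc theorem. The isotopy can avoid the boundary, the cone points and all the other balls. Hence the record determines the gluing.

For gluings along discs, the same argument applies to parametrised discs in $R$. The isotopies can be chosen to fix $A$.

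For a projective plane, we compare two bundle isomorphisms between links which induce the same bijection on components of $\widehat E$. After an isotopy, their difference covers the identity of $P^2$. It preserves each component of $\widehat E$ and commutes with the projection to the orientation cover $S^2$. Each component projects homeomorphically onto $S^2$, so the difference is the identity.

The condition in the statement depends only on the type of the isomorphism. It can therefore be tested by Theorem 3.1. ∎

*Proof of Theorem 4.1.* Find minimal reducing systems $\mathcal F$ in $M$ and $\mathcal F'$ in $M'$, and let $s=|\mathcal F|$.

Consider all assemblies with at most $s+1$ surfaces whose non-trivial atoms are those of $M$. They have at most $s+2$ atoms. Each trivial atom carries only finitely many bundles, and the proof of Lemma 4.4 shows that each gluing can be made in only finitely many ways. We can thus construct a finite list which contains all these assemblies up to isomorphism. Lemma 4.4 lets us remove repetitions.

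Join two entries by an edge if one is isomorphic to the result of deleting a surface from the system of the other. This relation is computable by Proposition 2.2 and Lemma 4.4. We claim that $M\cong M'$ if and only if $(M',\mathcal F')$ is isomorphic to an entry in the component of $(M,\mathcal F)$.

Moving along an edge does not change the underlying decorated manifold, so the condition is sufficient. Conversely, an isomorphism turns $\mathcal F'$ into a minimal reducing system of $M$. Lemma 4.2 and Proposition 4.3 then provide the required path. ∎

### 4.4. Manifolds, group actions and orbifolds

*Proof of the main theorem.*

**Manifolds.** Apply Theorem 4.1 with $H$ trivial and the subsurfaces empty.

**Boundary patterns.** Suppose that the free $H$-manifolds $E$ and $E'$ carry invariant graphs in their boundaries, with finitely many labels on the edges and complementary regions. We can decide whether some equivariant homeomorphism matches the labelled graphs.

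In the quotient, let $A$ consist of a regular neighbourhood of the graph and a small disc in each complementary region. Define $A'$ similarly. Any homeomorphism matching the graphs can be isotoped to send $A$ to $A'$. Up to isotopy, only finitely many homeomorphisms $A\to A'$ match the graphs, and each has finitely many equivariant lifts. Apply Theorem 4.1 to the lifts which respect the labels.

**Group actions.** Let $H$ act effectively and simplicially on a compact connected 3-manifold $X$. Stratify $X$ by its boundary and its isotropy groups. The strata of dimension at most one form an invariant graph $Z$. Add one orbit of vertices to each orbit of circle components of $Z$.

Remove an open invariant regular neighbourhood of $Z$, and cut along the remaining fixed surfaces. We obtain a manifold $E$ on which $H$ acts freely. Its boundary consists of parts of $\partial X$, copies of the fixed surfaces, and the frontier of the neighbourhood.

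As boundary pattern, take the curves and arcs separating these parts, together with the trace of one cross-section of the neighbourhood for each edge of $Z$, chosen equivariantly. Label each part by its kind. In addition, label each copy of a fixed surface by the involution of $H$ which fixed it.

By uniqueness of regular neighbourhoods, a conjugacy $X\to X'$ gives an equivariant homeomorphism $E\to E'$ matching the labelled patterns. Conversely, such a homeomorphism respects the regluing along the fixed surfaces, because this regluing is performed by the involutions in the labels. It then extends equivariantly by coning, first over the cross-sections and then over the neighbourhoods of the vertices of $Z$. Conjugacy is therefore decidable by the previous step.

**Orbifolds.** Let $Z$ be the union of the strata of dimension at most one, with a vertex added on each circle component. The exterior of $Z$ is a compact 3-manifold. Define the pattern as above, without cutting. Use the labels to distinguish mirrors from ordinary boundary, and to record the local groups of the edges and vertices of $Z$.

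The same coning argument shows that two orbifolds are isomorphic exactly when their exteriors are homeomorphic by a map matching the labelled patterns. This is the boundary pattern problem with $H$ trivial. ∎
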